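# Diederich–Fornæss index one implies global regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every smooth bounded pseudoconvex domain in $\mathbb C^n$ of Diederich–Fornæss index one, the $\bar\partial$-Neumann operators and Bergman projections preserve all Sobolev spaces $W^s$, $s\ge0$. This follows from a quantitative theorem that holds on every smooth bounded pseudoconvex domain and gives the exact Sobolev range on worm domains. We also prove the corresponding global regularity theorem for the complex Green operator on abstract CR manifolds.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a smooth bounded pseudoconvex domain. Write $D$ for $\bar\partial$ on $\Omega$, or for $\bar\partial_b$ on a CR manifold. Let $G_k$ be the Green operator of $DD^*+D^*D$ on $(0,k)$-forms. On $\Omega$ this is the $\bar\partial$-Neumann operator $N_k$. The *canonical operators in degree $k$* are
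$$G_k,\quad DG_k,\quad D^*G_k,\quad G_kD,\quad G_kD^*,\quad D^*G_kD,\quad DG_kD^* .$$
The Bergman or Szegő projection in degree $k-1$ is $I-D^*G_kD$. An operator is *exactly regular* if it is bounded on the $L^2$-Sobolev space $W^s$ for every $s\geq 0$. It then preserves smooth forms, that is, it is globally regular.

The *Diederich–Fornæss index* $\mathrm{DF}(\Omega)$ is the supremum of the $\eta\in(0,1)$ such that $-(-\rho)^\eta$ is plurisubharmonic in $\Omega$ for some smooth defining function $\rho$. Yum's *Steinness index* $\mathrm{St}(\Omega)$ is the infimum of the $\eta>1$ such that some $\rho^\eta$ is strictly plurisubharmonic just outside $\overline\Omega$.

### Previous results

- Boas and Straube [BS1] proved exact regularity when there is a plurisubharmonic defining function. In [BS2] they identified the role of D'Angelo forms.
- On worm domains, Barrett [Ba] showed that Sobolev estimates fail above an explicit threshold, and Christ [Ch] showed that global regularity fails.
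- Berndtsson and Charpentier [BC] proved $W^s$ estimates for $s<\mathrm{DF}/2$. This range never passes $1/2$.
- Kohn [Ko], Harrington [Ha], and Pinton and Zampieri [PZ] obtained higher estimates under additional control of the defining functions as $\eta\to1$.
- It is conjectured that $\mathrm{DF}=1$ alone implies global regularity; see [St2]. Liu and Straube [LS] proved this when sums of Levi eigenvalues are comparable, in particular in $\mathbb C^2$. Gupta and Straube [GS] treated the complex Green operator under a comparability condition.
- On abstract CR manifolds, Khanh and Raich [KR] proved exact regularity under a weak compactness condition, extending Straube and Zeytuncu [SZ].

These are the strongest results in this direction that I know. The literature is cited from memory.

### New results

**Theorem A.** *On every smooth bounded pseudoconvex $\Omega\subset\mathbb C^n$, the canonical operators in degrees $1\le k\le n$ and all Bergman projections are bounded on $W^s(\Omega)$ for*
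$$0\le s<\frac12\left(\frac{\mathrm{DF}}{1-\mathrm{DF}}+\frac{\mathrm{St}}{\mathrm{St}-1}\right).$$
*The second summand is read as $0$ if $\mathrm{St}=\infty$. In particular, these operators are exactly regular if $\mathrm{DF}(\Omega)=1$ or $\mathrm{St}(\Omega)=1$.*

This proves the conjecture in all dimensions. By Bell and Catlin [BeC], it follows that every proper holomorphic map from such an index-one domain onto a smooth bounded pseudoconvex domain in $\mathbb C^n$ extends smoothly to the closure.

Let $\varphi\ge0$ be smooth, even and convex, with zero set $[-\mu,\mu]$, $\mu>0$. The associated worm domain is
$$\mathcal W_\mu=\{|z_1+e^{i\log|z_2|^2}|^2<1-\varphi(\log|z_2|^2)\}.$$

**Theorem B.** *For $s\ge0$, the Bergman projection of $\mathcal W_\mu$ is bounded on $W^s$ if and only if $s<\pi/(2\mu)$.*

The "only if" part is Barrett's theorem [Ba]. We prove the "if" part.

Both theorems come from one boundary invariant. Let $M$ be a compact CR manifold of hypersurface type and dimension $2m+1$. We assume that $M$ is *pseudoconvex-oriented*: a nowhere vanishing real form $\theta$ annihilates $T^{1,0}M$, and the Levi form $\ell(Z,\bar W)=-i\,d\theta(Z,\bar W)$ is nonnegative. Let $\mathcal N_x\subset T^{1,0}_xM$ be its null space. Fix a Hermitian metric on $T^{1,0}M$ and a smooth volume form. For $M=b\Omega$ we use the Euclidean ones.

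A *D'Angelo form* is $\alpha=-\iota_Td\theta$, where $T$ is real, $\theta(T)=1$, and $\theta$ may be replaced by any smooth positive multiple. Thus $\alpha(Y)=\theta([T,Y])$ whenever $\theta(Y)\equiv0$.

For a smooth real 1-form $a$, choose a real form $a^c$ with $a^c(Z)=-ia(Z)$ on $T^{1,0}M$. Define Hermitian forms
$$|a|^2(Z,\bar W)=a(Z)\overline{a(W)},\qquad \mathcal L_a(Z,\bar W)=\tfrac1{2i}\,da^c(Z,\bar W).$$
The form $a^c$ is unique up to a multiple of $\theta$, so $\mathcal L_a$ is well defined on $\mathcal N$. For an ambient form $a=\sum (a_jdz_j+\bar a_jd\bar z_j)$ in $\mathbb C^n$, it is the restriction of
$$\mathcal L_a(Z,\bar Z)=\operatorname{Re}\sum_{j,l}\frac{\partial a_j}{\partial\bar z_l}Z_j\bar Z_l. \tag{1.1}$$
In particular $\mathcal L_{dh}$ is the complex Hessian of $h$.

Call $a$ *null-closed* if $da(Z,W)=0$ for all $Z,W\in\mathcal N_x$ and all $x$. Both this property and $\mathcal L_a|_{\mathcal N}$ depend only on $a|_{T^{1,0}M}$. Call a Hermitian form *$q$-positive on $\mathcal N$* if its trace is positive on every $q$-dimensional subspace of every $\mathcal N_x$.

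**Definition.** $\sigma_q(M)$ is the supremum of the $s\ge0$ for which there exist a D'Angelo form $\alpha$ and a null-closed form $\psi$ such that
$$\mathcal L_\psi-|\psi|^2-s^2|\alpha|^2\quad\text{is $q$-positive on }\mathcal N. \tag{1.2}$$

**Theorem C.** *For $1\le q\le k\le n$, the canonical operators of $\Omega$ in degree $k$ are bounded on $W^s(\Omega)$ for $0\le s<\sigma_q(b\Omega)$.*

**Theorem D.** *Let $1\le q\le m/2$. Suppose that $\sigma_q(M)=\infty$ and that $\mathcal L_{d\lambda}$ is $q$-positive on $\mathcal N$ for some smooth real function $\lambda$. Then for $q\le k\le m-q$:*

- *the harmonic $(0,k)$-forms are smooth and form a finite-dimensional space;*
- *the canonical operators in degree $k$, and the projections $\bar\partial_b\bar\partial_b^*G_k$ and $\bar\partial_b^*\bar\partial_bG_k$, are exactly regular.*

*If $q=1$, then $G_0$, $G_m$ and the Szegő projection are also exactly regular. The hypotheses hold with $q=1$ for $M=b\Omega$ whenever $n\ge3$ and $\mathrm{DF}(\Omega)=1$.*

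Theorem D contains the main theorem of [KR]; see §2. I do not claim that $\sigma_q=\infty$ is necessary for exact regularity in general.

**Method.** Conjugating $\bar\partial$ by $s$ tangential derivatives, as in [Ch, Ko], produces $\bar\partial+s\alpha^{0,1}\wedge$. Curvature controls contraction with $\alpha$, but it does not control the wedge product. We avoid estimating the wedge product. Instead we compare the complexes twisted by $s\alpha$ and $-s\alpha$ with a third complex, twisted by $\psi$, and work on the kernel of the third. This comparison is inspired by the change of weights in [BC]. The twisted operators are complexes only modulo compact errors, which we remove using Calkin's representation [Ca]. A Fredholm index argument then gives regularity.

## 2. Lower bounds for $\sigma_q$

**Lemma 2.1.**

(a) *D'Angelo forms are null-closed. Their restrictions to $\mathcal N$ form an affine space $\{\alpha+dh\}$.*

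(b) *Suppose some $\mathcal L_{d\lambda}$ is $q$-positive on $\mathcal N$. Then $\sigma_q$ is unchanged if the traces in (1.2) are only required to be nonnegative.*

*Proof.* (a) (Compare [BS2].) Put $\Xi=d\theta-\alpha\wedge\theta$. Then $\iota_T\Xi=0$, and $\iota_Z\Xi=0$ at $x$ for $Z\in\mathcal N_x$. By integrability, $\Xi(Z,W)\equiv0$ for sections of $T^{1,0}M$. Hence $(\mathrm{Lie}_T\Xi)(Z,W)=0$ for $Z,W\in\mathcal N_x$. Since $\mathrm{Lie}_T\theta=-\alpha$, we have $\mathrm{Lie}_T\Xi=-d\alpha-(\mathrm{Lie}_T\alpha)\wedge\theta$. So $d\alpha(Z,W)=0$.

For $Z\in\mathcal N$, the value $\alpha(Z)=d\theta(Z,T)$ is independent of $T$. It increases by $Zh$ when $\theta$ is replaced by $e^h\theta$.

(b) For $\psi_0=\varepsilon\,d\lambda$ with $\varepsilon>0$ small, $\mathcal L_{\psi_0}-|\psi_0|^2$ is $q$-positive. The map $\psi\mapsto\mathcal L_\psi-|\psi|^2$ is concave. So if $(\psi,\alpha,s)$ satisfies the weak inequality, then $((1-\tau)\psi+\tau\psi_0,\ \alpha,\ s\sqrt{1-\tau})$ satisfies (1.2) for $0<\tau<1$. ∎

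On $b\Omega$, part (b) applies with $\lambda=|z|^2$. The next inequality is due to Liu and Yum [Li, Yu]; see also [AY]. We prove it to fix the normalization.

**Lemma 2.2.** *Suppose either that $0<\eta<1$ and $-(-\rho)^\eta$ is plurisubharmonic in $\Omega$, or that $\eta>1$ and $\rho^\eta$ is plurisubharmonic just outside $\overline\Omega$. Put $t=\eta/(\eta-1)$. Then some D'Angelo form satisfies $\mathcal L_{t\alpha}\ge|t\alpha|^2$ on $\mathcal N$.*

*Proof.* Choose a $(1,0)$-field $\xi$ near $b\Omega$ with $\xi\rho=1$. Take $\theta=-i\partial\rho|_{b\Omega}$ and $T=i(\xi-\bar\xi)$. On $T^{1,0}b\Omega$, the form $\alpha$ agrees with the ambient form with coefficients $\alpha_j=\sum_l\rho_{j\bar l}\bar\xi_l$.

Fix $Z\in\mathcal N_x$. Put $\nu=(\xi+\bar\xi)/2$, $A=\alpha(Z)$ and $\beta=\sum\rho_{jl}Z_j\xi_l$. Since $Z$ is null, $\sum_j\rho_{j\bar l}Z_j=A\rho_{\bar l}$. Differentiating $\xi\rho=1$ gives $\sum\rho_lZ(\xi_l)=-\beta$. So (1.1) gives
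$$\mathcal L_\alpha(Z,\bar Z)=\sum(\nu\rho_{j\bar l})Z_j\bar Z_l-\operatorname{Re}(A\bar\beta).$$
For $w\in\mathbb C$, consider the vector $W=Z+\varepsilon\big(w-\tfrac12(A+\beta)\big)\xi$ at the point $x+\varepsilon\nu$. Up to $O(\varepsilon^2)$,
$$\rho=\varepsilon,\qquad \partial\rho(W)=\varepsilon w,\qquad
\partial\bar\partial\rho(W,\bar W)=\varepsilon\big[\mathcal L_\alpha(Z,\bar Z)-|A|^2+2\operatorname{Re}(A\bar w)\big].$$
The hypothesis says that $\partial\bar\partial\rho(W,\bar W)+(\eta-1)\rho^{-1}|\partial\rho(W)|^2\ge0$ for small $\varepsilon$ of the same sign as $t$. Take $w=A/(1-\eta)$ and let $\varepsilon\to0$. This gives $t\big[\mathcal L_\alpha(Z,\bar Z)-t|A|^2\big]\ge0$. ∎

**Theorem C implies Theorem A.** Take $(t_1,\alpha_1)$ with $t_1<0$ from the interior case of Lemma 2.2, and $(t_2,\alpha_2)$ with $t_2>0$ from the exterior case. If $\mathrm{St}=\infty$, take $t_2=0$ and $\alpha_2=\alpha_1$. Put
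$$\psi=\frac{t_1\alpha_1+t_2\alpha_2}2,\qquad \alpha=\frac{t_2\alpha_2-t_1\alpha_1}{t_2-t_1},\qquad s=\frac{t_2-t_1}2.$$
By Lemma 2.1(a), $\psi$ is null-closed and $\alpha$ agrees on $\mathcal N$ with a D'Angelo form. On $\mathcal N$,
$$\mathcal L_\psi\ge\tfrac12\big(|t_1\alpha_1|^2+|t_2\alpha_2|^2\big)=|\psi|^2+s^2|\alpha|^2 .$$
So $\sigma_1\ge(t_2-t_1)/2$ by Lemma 2.1(b). Now optimize the exponents. This also proves the last sentence of Theorem D. ∎

**Theorem C implies Theorem B.** The weakly pseudoconvex points of $b\mathcal W_\mu$ form the annulus $z_1=0$, $|\log|z_2|^2|\le\mu$ (see [St1, Ch. 5]). Write $z_2=e^{\zeta/2}$ locally and $x=\operatorname{Re}\zeta$. A defining function is $\rho=|z_1|^2+2\operatorname{Re}(z_1e^{-ix})+\varphi(x)$.

On the annulus, $\mathcal N$ is spanned by $Z=\partial_\zeta$. With $\xi=e^{ix}\partial_{z_1}$ there, we find $\alpha(Z)=i/2$. For $0<t<\pi/(2\mu)$, take $\psi=dh$ with $h=-\log\cos(tx)$ near the annulus. Then
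$$(\mathcal L_\psi-|\psi|^2)(Z,\bar Z)=\tfrac14(h''-h'^2)=t^2/4=t^2|\alpha(Z)|^2.$$
Hence $\sigma_1\ge\pi/(2\mu)$. ∎

**Theorem D contains [KR, Theorem 1.1].** The hypotheses there supply the function $\lambda$ of Theorem D. They also give functions $|\lambda_\varepsilon|\le C$ and D'Angelo forms $\alpha_\varepsilon$ such that $\mathcal L_{d\lambda_\varepsilon}-c\varepsilon^{-1}|\alpha_\varepsilon|^2$ has nonnegative $q$-traces on $\mathcal N$, with $c,C>0$ independent of $\varepsilon$. For $h=e^{\lambda_\varepsilon-C}\in[e^{-2C},1]$ we have $\mathcal L_{dh}-|dh|^2\ge h\mathcal L_{d\lambda_\varepsilon}$. So $\sigma_q=\infty$.

It remains to prove Theorems C and D.

## 3. Three Hilbert complexes

A *Hilbert complex* is a finitely graded Hilbert space $H=\bigoplus H_k$ with a closed, densely defined operator $D$ of degree one such that $\operatorname{Ran}D\subset\ker D$. Its *form domain* $\mathcal D=\operatorname{Dom}D\cap\operatorname{Dom}D^*$ carries the graph norm.

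Given bounded operators $B_a,B_b$ of degree one, put $D_a=D+B_a$, $D_b=D+B_b$, and
$$Q_{a,b}(u,v)=(D_au,D_bv)+(D_b^*u,D_a^*v),\qquad Q_a(v)=Q_{a,a}(v,v).$$
We write $Q$ for the untwisted form. A bounded sesquilinear form is called invertible, Fredholm or compact if the operator representing it is.

Closed subspaces $E,E'$ of a Hilbert space are *paired* if the inner product on $E\times E'$ is invertible. Equivalently, the space is the topological direct sum $E\dotplus E'^\perp$. This relation is symmetric.

**Lemma 3.1.** *Suppose that $D_a,D_b,D_c$ are Hilbert complexes, and put $X=(B_a-B_c)^*$, $Y=(B_b-B_c)^*$. Suppose that for some $\varepsilon>0$ and $0<\kappa\le1$,*
$$\|Xv\|^2+\|Yv\|^2+\varepsilon\|v\|^2\le\kappa^2Q_c(v)\qquad(v\in\mathcal D_k,\ k\ge q). \tag{3.1}$$

(i) *Then $Q_{a,b}$ is invertible in every degree $k\ge q$.*

(ii) *If $\Phi$ is bounded, invertible and of degree zero, and $3\kappa<(\|\Phi\|\|\Phi^{-1}\|)^{-2}$, the same holds for the form built from $\Phi D_a\Phi^{-1}$ and $\Phi D_b\Phi^{-1}$.*

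*Proof.* Since $X,Y$ are bounded, we may decrease $\varepsilon$ and $\kappa$ slightly and assume $\kappa<1$. Throughout, $k\ge q$.

*Step 1: exactness.* Put $Z_j=\ker D_c\cap H_j$ and $V_k=Z_k\cap\operatorname{Dom}D^*$. By (3.1), $V_k$ is a Hilbert space with norm $\|D_c^*v\|$. Since $Z_k^\perp\subset\ker D_c^*$, the range of $D_c^*$ in $H_{k-1}$ is $D_c^*V_k$. This range is closed, so it equals $Z_{k-1}^\perp$.

Thus $(h,v)\mapsto h+D_c^*v$ is unitary from $Z_{k-1}\oplus V_k$ onto $H_{k-1}$. Replacing $D_c^*$ by $D_a^*$ changes this map by an operator of norm at most $\kappa<1$. Therefore
$$Z_{k-1}\oplus V_k\to H_{k-1},\quad(h,v)\mapsto h+D_a^*v,\quad\text{is an isomorphism.} \tag{3.2}$$

Let $w\in H_k\cap\operatorname{Dom}D^*$. By (3.2) in the next degree, $w=h+D_a^*v$ with $h\in Z_k$. Since $D_a^*$ maps its domain into its kernel, $h\in V_k$ and $D_a^*w=D_a^*h$. Hence
$$\operatorname{Ran}D_a^*\cap H_{k-1}=D_a^*V_k, \tag{3.3}$$
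and this space is closed by (3.2). If $D_a^*w=0$, then $h=0$ by (3.2). So $\ker D_a^*=\operatorname{Ran}D_a^*$ in $H_k$. By the closed range theorem, $\operatorname{Ran}D_a=\ker D_a$ in $H_k$. The same statements hold for $b$.

*Step 2: pairing.* For $v\in V_k$, put $x=D_c^*v$, $y=Xv$, $z=Yv$. Then
$$2\operatorname{Re}(D_a^*v,D_b^*v)=\|x+y+z\|^2+\|x\|^2-\|y\|^2-\|z\|^2\ge(1-\kappa^2)\|x\|^2 .$$
By Lax–Milgram and (3.3), $\operatorname{Ran}D_a^*$ and $\operatorname{Ran}D_b^*$ are paired in $H_{k-1}$. Thus
$$H_j=\ker D_a\dotplus\operatorname{Ran}D_b^*=\ker D_b\dotplus\operatorname{Ran}D_a^*\qquad(j\ge q-1). \tag{3.4}$$

*Step 3: invertibility.* By Step 1 and (3.4), $H_k=\ker D_a\dotplus\ker D_b^*$. So $u\mapsto(D_au,D_b^*u)$ is an isomorphism from $\mathcal D_k$ onto
$$(\operatorname{Ran}D_a\cap H_{k+1})\oplus(\operatorname{Ran}D_b^*\cap H_{k-1}).$$
The same holds with $a$ and $b$ exchanged. Under these isomorphisms, $Q_{a,b}$ is the direct sum of two inner product pairings. The one in degree $k-1$ is invertible by Step 2. The one in degree $k+1$ is between $\ker D_a$ and $\ker D_b$, and it is invertible by (3.4). This proves (i).

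For (ii), conjugation by $\Phi$ preserves exactness and closed range. It applies $\Phi'=(\Phi^{-1})^*$ to the ranges of the adjoints. We have
$$\operatorname{Re}\big(\Phi'(x+y),\Phi'(x+z)\big)\ge\big(\|\Phi\|^{-2}-3\kappa\|\Phi^{-1}\|^2\big)\|x\|^2 .$$
So the new ranges are paired, and Step 3 applies to the conjugated complexes. ∎

## 4. Complexes modulo compact operators

Fix a free ultrafilter on $\mathbb N$. Give the weakly null sequences in $H$ the semi-inner product $\lim(x_\nu,y_\nu)$, taken along the ultrafilter. Let $\widehat H$ be the associated Hilbert space.

A bounded operator $E$ induces an operator $\widehat E$, compatibly with sums, products and adjoints. Compact operators induce $0$. If $\widehat E$ is invertible, then $E$ is Fredholm, because otherwise $E$ or $E^*$ would tend to zero on an orthonormal sequence.

Call $B_a$ *admissible* if $(D_au,D_a^*v)$ is a compact form on $\mathcal D\times\mathcal D$.

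**Proposition 4.1.** *There is a Hilbert complex $(\mathbf H,\mathbf D)$, with $\mathbf H$ a closed graded subspace of $\widehat H$, that has the following properties. Here $\mathbf E$ denotes the compression of $\widehat E$ to $\mathbf H$, $\mathbf D_a=\mathbf D+\mathbf B_a$, and $\mathbf Q_{a,b}$ is the corresponding form.*

(a) *If $E$ is bounded on $H$ and compact from $\mathcal D$ to $H$, then $\widehat E=0$ on $\mathbf H$.*

(b) *If $B_a$ is admissible, then $\mathbf D_a$ is a Hilbert complex.*

(c) *If $B_a,B_b$ are admissible and $\mathbf Q_{a,b}$ is invertible in degree $k$, then $Q_{a,b}$ is Fredholm on $\mathcal D_k$.*

(d) *Let $B_a$ be admissible and let $\Theta$ be bounded and self-adjoint on $H_k$. Suppose $\liminf\,[Q_a(v_\nu)-(\Theta v_\nu,v_\nu)]\ge0$ for all weakly null sequences in $\mathcal D_k$. Then $\mathbf Q_a(v)\ge(\widehat\Theta v,v)$ on the form domain of $\mathbf D$ in degree $k$.*

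(e) *Let $\Phi$ be bounded, self-adjoint and of degree zero. Suppose $\Phi\mathcal D\subset\mathcal D$ and $[D,\Phi]=C$ on $\mathcal D$, with $C$ bounded on $H$. Then $\mathbf H$ reduces $\widehat\Phi$, the operator $\boldsymbol\Phi$ preserves $\operatorname{Dom}\mathbf D$, and $[\mathbf D,\boldsymbol\Phi]=\mathbf C$.*

*Proof.* The operator $R=(1+DD^*+D^*D)^{-1/2}$ is unitary from $H$ onto $\mathcal D$ and commutes with $D$ and $D^*$. The bounded operator $F=DR$ satisfies $F^*=D^*R$ and
$$F^2=0,\qquad FR=RF,\qquad F^*F+FF^*=1-R^2 .$$
Pass to $\widehat H$ and omit the hats on operators. Put $K=\ker R$ and $\mathbf H=K^\perp=\overline{\operatorname{Ran}R}$, with orthogonal projections $p'$ and $p$ respectively. Part (a) is immediate.

On each spectral subspace $\{2^{-j-1}<R\le2^{-j}\}$, the operator $FR^{-1}$ is bounded and has square zero. Let $\mathbf D$ be the orthogonal sum of these operators. On each summand, $\|v\|^2+\|\mathbf Dv\|^2+\|\mathbf D^*v\|^2=\|R^{-1}v\|^2$. So $R$ is unitary from $\mathbf H$ onto the form domain of $\mathbf D$, and this domain is a core for $\mathbf D$ and for $\mathbf D^*$.

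Put $S_a=F+B_aR$ and $S_a'=F^*+B_a^*R$. Then $pS_a=\mathbf D_aR$ and $pS_a'=\mathbf D_a^*R$. Admissibility gives $S_a'^*S_a=0$. Multiplying this identity and its adjoint on the left by $p'$ gives
$$Fp'S_a=0,\qquad F^*p'S_a'=0 .$$
On $K$ we have $F^*F+FF^*=1$, so $\ker F$ and $\ker F^*$ are orthogonal there. Hence $p'S_a$ and $p'S'_a$ have orthogonal ranges. Since $S_a$ and $S'_a$ have orthogonal ranges, so do $pS_a$ and $pS_a'$. By the core property, $\operatorname{Ran}\mathbf D_a\perp\operatorname{Ran}\mathbf D_a^*$. This proves (b).

Define $J_{a,b}=F^*p'S_a+Fp'S_b':\widehat H_k\to K_k$. It is the identity on $K_k$, and $FJ_{a,b}=p'S_a$, $F^*J_{a,b}=p'S_b'$. Therefore
$$(S_ax,S_by)+(S_b'x,S_a'y)=\mathbf Q_{a,b}(Rx,Ry)+(J_{a,b}x,J_{b,a}y). \tag{4.1}$$
The left side is the form induced by $Q_{a,b}(R\,\cdot,R\,\cdot)$. The map $x\mapsto(Rx,J_{a,b}x)$ is triangular, and is an isomorphism from $\widehat H_k$ onto the sum of the degree $k$ form domain and $K_k$. The same holds for $J_{b,a}$. This proves (c).

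For (d), the hypothesis gives $\|S_ax\|^2+\|S_a'x\|^2\ge(\Theta Rx,Rx)$ on $\widehat H_k$. Choose $x$ with $Rx=v$ and $J_{a,a}x=0$, and use (4.1).

For (e), the operator $\Phi_1=R^{-1}\Phi R$ is bounded on the original space $H$. It satisfies $\Phi R=R\Phi_1$ and $F\Phi_1=\Phi F+CR$. On $\widehat H$, the first identity shows that $\Phi$ preserves $\operatorname{Ran}R$. Being self-adjoint, $\Phi$ commutes with $p$. Applying $p$ to the second identity gives the commutator formula on the form domain. It extends to $\operatorname{Dom}\mathbf D$ by closure. ∎

## 5. From the Fredholm property to regularity

**Lemma 5.1.** *Let $A\ge1$ be self-adjoint of degree zero on $H$. Suppose all real powers of $A$ preserve a dense subspace $\mathcal E\subset\mathcal D_k$ and are defined on $D\mathcal E$ and $D^*\mathcal E$. Suppose*
$$d_s=A^sDA^{-s},\qquad\delta_s=A^sD^*A^{-s}\qquad(s\in\mathbb R)$$
*extend to norm-continuous families of bounded operators $\mathcal D_k\to H$. Suppose that $d_s-(D+sB)$ and $\delta_s-(D^*-sB^*)$ are compact, for a bounded $B$ of degree one. Finally, suppose that $Q_{a,b}$, with $B_a=sB$ and $B_b=-sB$, is Fredholm on $\mathcal D_k$ for $0\le s\le s_0$.*

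*Let $0\le s\le s_0$ and $f,g,h\in\operatorname{Dom}A^s$. If $u\in\mathcal D_k$ satisfies*
$$Q(u,v)=(f,v)+(g,Dv)+(h,D^*v)\qquad(v\in\mathcal D_k), \tag{5.1}$$
*then $u,Du,D^*u\in\operatorname{Dom}A^s$.*

*Proof.* The forms
$$\widetilde Q_s(w,v)=(d_sw,d_{-s}v)+(\delta_sw,\delta_{-s}v)$$
are Fredholm for $0\le s\le s_0$ and continuous in $s$. Since $\widetilde Q_0=Q$ is Hermitian, they have index zero.

On $\mathcal E$ we have $DA^{-s}=A^{-s}d_s$ and $d_{-s}A^{-s}=A^{-s}D$, and likewise for $D^*$ and $\delta$. So $A^{-s}$ is bounded on $\mathcal D_k$, these identities extend to $\mathcal D_k$, and
$$\widetilde Q_s(w,A^{-s}v)=Q(A^{-s}w,v). \tag{5.2}$$

Let $\mathcal K=\ker Q$, which is finite-dimensional. By (5.2), $A^{-s}$ injects the left kernel of $\widetilde Q_s$ into $\mathcal K$, and injects $\mathcal K$ into the right kernel. The two kernels have equal dimension, so both injections are onto. In particular $\mathcal K\subset A^{-s}\mathcal D_k$.

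The functional $\phi(v)=(A^sf,v)+(A^sg,d_{-s}v)+(A^sh,\delta_{-s}v)$ satisfies $\phi(A^{-s}v)=Q(u,v)$. So it vanishes on the right kernel $A^{-s}\mathcal K$, and $\phi=\widetilde Q_s(w,\cdot)$ for some $w\in\mathcal D_k$. By (5.2), $u-A^{-s}w\in\mathcal K$. Thus $u\in A^{-s}\mathcal D_k$, and the identities above give the conclusion. ∎

When $Q$ is Fredholm in degree $k$, the canonical operators exist and are bounded on $L^2$. They are the maps sending $f$, $g$ or $h$ to $u$, $Du$ or $D^*u$ in (5.1), with the harmonic parts of $f$ and $u$ removed. So Lemma 5.1 says that they preserve $\operatorname{Dom}A^s$.

### Pseudodifferential preliminaries

Let $\Sigma^\pm=\{\pm\tau\theta:\tau>0\}\subset T^*M$ and $\Sigma=\Sigma^+\cup\Sigma^-$. Let $\alpha$ be the D'Angelo form of $(\theta,T)$. Choose an auxiliary Riemannian metric in which $T$ is a unit normal to $\ker\theta$.

Let $\Lambda\ge1$ be a degree-preserving classical operator of order one on forms on $M$, with scalar principal symbol $|\xi|$, self-adjoint for the original $L^2$ product. A square root of a connection Laplacian plus one will do. By Seeley's theorem [Se], $\Lambda^s$ is a holomorphic family of classical operators with principal symbol $|\xi|^s$. So for a first-order differential operator $P$, the operator $\Lambda^sP\Lambda^{-s}-P$ has order zero and depends norm-continuously on $s$ and on the coefficients of $P$.

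Let $e$ be a bundle map and $Y$ a complex vector field, acting through a connection. Suppose that $\theta(Y)=0$ or that $e$ commutes with $\Lambda$. Then the principal symbol satisfies
$$\operatorname{symb}_0(\Lambda^s\,eY\,\Lambda^{-s}-eY)=s\,\theta([T,Y])\,e\quad\text{on }\Sigma. \tag{5.3}$$
Indeed, $|\xi|$ and $|\xi(T)|$ agree to first order on $\Sigma$. So the symbol of $[\Lambda^s,Y]\Lambda^{-s}$ there is $s\,\xi([T,Y])/\xi(T)$. The only other contribution comes from $(\Lambda^se\Lambda^{-s}-e)Y$, and it vanishes on $\Sigma$ under either assumption.

Next, let $E$ have order zero with principal symbol vanishing on $\Sigma$. Let $\mathcal P$ be a first-order differential operator whose symbol is injective off $\Sigma$. Then for every $\varepsilon>0$,
$$\|Ew\|^2\le\varepsilon\|w\|^2+C_\varepsilon\big(\|\mathcal Pw\|_{-1}^2+\|w\|_{-1}^2\big). \tag{5.4}$$
This is Gårding's inequality, since $\varepsilon+C|\xi|^{-2}\operatorname{symb}(\mathcal P^*\mathcal P)-\operatorname{symb}(E^*E)$ is positive definite for large $C$.

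### Algebraic preliminaries

From now on $B_a=a^{0,1}\wedge$, for a real 1-form $a$. Given an orthonormal frame $L_j$ with dual frame $\omega_j$, put $e_j=\bar\omega_j\wedge$. For a Hermitian form $\Theta$, put
$$\Theta^+=\sum\Theta(L_j,\bar L_l)\,e_le_j^*,\qquad \Theta^-=\sum\Theta(L_j,\bar L_l)\,e_j^*e_l .$$
Then $(|a|^2)^+=B_aB_a^*$ and $(|a|^2)^-=B_a^*B_a$.

At $x\in M$, choose the frame so that $\{L_j\}_{j\in I}$ spans $\mathcal N_x$. Let $\mathcal N^+_x$ be the span of the $\bar\omega_J$ with $J\subset I$. For forms on $M$, let $\mathcal N^-_x$ be the span of those with $J^c\subset I$. We use three facts.

**(F1)** On $M$, we have $\ell^\pm\ge0$ and $\ker\ell^\pm=\mathcal N^\pm$. If $\Theta$ is continuous and $q$-positive on $\mathcal N$, then $\Theta^+$ is uniformly positive on $\mathcal N^+$ in degrees $\ge q$, and $\Theta^-$ is uniformly positive on $\mathcal N^-$ in degrees $\le m-q$. This follows by diagonalization and compactness.

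**(F2)** We have $D_a^2=\beta\wedge$ with $\beta=Da^{0,1}$, so $(D_au,D_a^*v)=(\beta\wedge u,v)$ on $\mathcal D$. If $a$ is null-closed, every term of $\beta$ contains an index outside $I$. Hence $(\beta\wedge)^*$ vanishes on $\mathcal N^+$, and $\beta\wedge$ vanishes on $\mathcal N^-$.

**(F3)** Let $\Gamma,\Theta$ be continuous bundle maps over a compact base, with $\Theta$ Hermitian and nonnegative on $\ker\Gamma$. By compactness, $\Theta+\varepsilon+C_\varepsilon\Gamma^*\Gamma\ge0$ for each $\varepsilon>0$. So if $w_\nu$ is bounded in $L^2$ and $\Gamma w_\nu\to0$, then $\liminf(\Theta w_\nu,w_\nu)\ge0$. Taking $\Theta=-E^*E$ shows that $Ew_\nu\to0$ for every bundle map $E$ vanishing on $\ker\Gamma$.

## 6. Proof of Theorem C

Let $M=b\Omega$, and let $D$ be the maximal $\bar\partial$ operator on $L^2(\Omega)$. Fix $\psi,\alpha,s_0$ satisfying (1.2). The same $\psi$ and $\alpha$ work for all $0\le s\le s_0$.

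Let $r$ be the signed distance to $M$, and identify a collar $U$ with $M\times(-r_0,0]$ along normal lines. Put $\bar\omega_0=2\bar\partial r$ and $e_0=\bar\omega_0\wedge$. The dual unit field is $\bar L_0=\frac12\partial_r+Y$, where $Y$ is tangent to the level sets of $r$.

Extend $\psi$ arbitrarily to a smooth real form on $\overline\Omega$. Extend $\alpha|_{T^{1,0}M}$ to a smooth real form on $\overline\Omega$ satisfying
$$\alpha(\bar L_0)=\theta([T,Y])\quad\text{on }M. \tag{6.1}$$

### Step 1. The basic identity

The smooth forms with $e_0^*v=0$ on $M$ are dense in $\mathcal D$. For them, the Morrey–Kohn identity (see [St1, Ch. 2] for both facts) is the case $a=0$ of
$$Q_a(v)=\sum_j\|(\partial_{\bar z_j}+\bar a_j)v\|^2+\int_M\langle\ell^+v,v\rangle\,dS+2(\mathcal L_a^+v,v). \tag{6.2}$$
Here $\ell$ is normalized as $\partial\bar\partial r$, and $\mathcal L_a$ is given by (1.1). The general case follows by expanding $Q_a(v)$ and using
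$$B_aB_a^*+B_a^*B_a=\sum|a_j|^2,\qquad
B_a^*\bar\partial+\bar\partial B_a^*=\sum a_j\partial_{\bar z_j}+\sum\frac{\partial a_j}{\partial\bar z_l}(d\bar z_l\wedge)(d\bar z_j\wedge)^* .$$
In particular, $Q_a(v)\ge2(\mathcal L_a^+v,v)$ on $\mathcal D$. Also, the $\mathcal D$-norm controls all $\bar z$-derivatives, and therefore the interior $W^1$ norms.

### Step 2. Concentration on the null space

Choose a smooth bundle map $\Gamma$ on $\overline\Omega$ with three components. The first is multiplication by a defining function. The other two restrict on $M$ to $v\mapsto e_0^*v$ and $v\mapsto\ell^+v_{\rm tan}$, where $v_{\rm tan}$ is the tangential part of $v$. The kernel of $\Gamma$ is $\mathcal N^+$ over $M$ and zero over $\Omega$.

The standard estimate for the Dirichlet problem and (6.2) give, for smooth $v\in\mathcal D$,
$$\|\Gamma v\|_{W^{1/2}}\le C\big(\|\Delta(\Gamma v)\|_{W^{-1}}+\|\Gamma v\|_{L^2(M)}\big)\le C'\|v\|_{\mathcal D}.$$
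So $\Gamma:\mathcal D\to L^2$ is compact. By (F2) and (F3), $B_a$ is admissible whenever $a$ is null-closed. This applies to $\psi$ and $\pm s\alpha$.

### Step 3. The Fredholm property

By (1.2), (F1) and the parallelogram law, there is $\varepsilon>0$ such that
$$2\mathcal L_\psi^+\ge B_{\psi-s\alpha}B_{\psi-s\alpha}^*+B_{\psi+s\alpha}B_{\psi+s\alpha}^*+\varepsilon$$
on $\mathcal N^+$ in degrees $\ge q$, for $0\le s\le s_0$. Apply Step 1, (F3) and Proposition 4.1(d). Since $\|\mathbf B^*v\|\le\|\widehat B^*v\|$, we obtain, in these degrees,
$$\mathbf Q_\psi(v)\ge\|\mathbf B^*_{\psi-s\alpha}v\|^2+\|\mathbf B^*_{\psi+s\alpha}v\|^2+\varepsilon\|v\|^2 .$$
Lemma 3.1(i) applies to $\mathbf D_{s\alpha},\mathbf D_{-s\alpha},\mathbf D_\psi$. By Proposition 4.1(c), $Q_{s\alpha,-s\alpha}$ is Fredholm on $\mathcal D_k$ for $k\ge q$ and $0\le s\le s_0$.

### Step 4. Conjugation

Multiplying by the square root of the volume density, identify $L^2(U)$ with $L^2(dr;L^2(M))$. The Euclidean coefficients of $\bar\omega_0$ are constant on normal lines. Hence $e_0$ is independent of $r$, and
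$$\bar\partial=\tfrac12e_0\partial_r+P(r),\qquad P(r)=e_0Y+\sum_{j\ge1}e_j\bar L_j+\text{terms of order zero}.$$
Here the $L_j$, $j\ge1$, form a local orthonormal frame of tangential $(1,0)$-fields.

Define $\Lambda$ on tangential forms as in §5, and extend it by $\Lambda(e_0u)=e_0\Lambda u$. It then commutes with $e_0$ and $e_0^*$. Choose a smooth $0\le\chi(r)\le1$ equal to $1$ near $0$ and to $0$ near $-r_0$. Put $A=\Lambda^{\chi(r)}$ on $U$ and $A=1$ elsewhere. This operator is self-adjoint, $A\geq1$, and its powers preserve smoothness and the boundary condition.

With $E_s(r)=\Lambda^{s\chi(r)}P(r)\Lambda^{-s\chi(r)}-P(r)$, we have
$$d_s=\bar\partial-\tfrac s2\chi'e_0\log\Lambda+E_s(r),\qquad
\delta_s=\bar\partial^*+\tfrac s2\chi'e_0^*\log\Lambda+E_{-s}(r)^* .$$
The logarithmic terms are compact from $\mathcal D_k$ to $L^2$, by the interior $W^1$ bound and Rellich's lemma. The operators $E_s(r)$ are bounded and norm-continuous in $(s,r)$. So $d_s$ and $\delta_s$ are norm-continuous families $\mathcal D_k\to L^2$.

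Let $E(r)$ be $E_s(r)-sB_\alpha$ or $E_{-s}(r)^*+sB_\alpha^*$. By (5.3) and (6.1), the principal symbol of $E(0)$ vanishes on $\Sigma$. We claim that $E$ is compact from $\mathcal D_k$ to $L^2(U)$.

Let $\mathcal P(r)$ collect the tangential $(0,1)$-derivatives of the coefficients. By norm continuity, (5.4) holds for $E(r)$ and $\mathcal P(r)$, with $2\varepsilon$ in place of $\varepsilon$, when $|r|<r_\varepsilon$. Also
$$\|\mathcal P(r)w\|_{-1}^2\le C\|\mathcal P(r)w\|\,\|w\|_{-1}.$$
Let $v_\nu$ be weakly null in $\mathcal D_k$. Then:

- $\mathcal P(r)v_\nu$ is bounded in $L^2(U)$, by (6.2);
- $\Lambda^{-1}v_\nu$ is bounded in $W^1(U)$, because $\partial_r=2\bar L_0-2Y$, so it tends to zero in $L^2(U)$;
- $v_\nu\to0$ in $L^2$ on compact subsets of $\Omega$.

Integrating in $r$ gives $\limsup\|Ev_\nu\|^2\le2\varepsilon\sup\|v_\nu\|^2$. This proves the claim. Away from the collar, $B_\alpha$ and $B_\alpha^*$ are compact on $\mathcal D_k$ by the interior bound. So all hypotheses of Lemma 5.1 hold with $B=B_\alpha$.

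### Step 5. Normal derivatives

Let $u$ solve (5.1) with $f,g,h\in W^s(\Omega)\subset\operatorname{Dom}A^s$, where $0\le s\le s_0$. Let $w$ be any of $u,\bar\partial u,\bar\partial^*u$. Lemma 5.1 gives $w\in L^2(dr;W^s(M))$ near $M$.

In $\Omega$ we have $-\frac14\Delta u=f+\vartheta g+\bar\partial h$, where $\vartheta$ is the formal adjoint of $\bar\partial$. So $\Delta w$ is the restriction of an element of $W^{s-2}(\mathbb C^n)$. These two properties imply that $w\in W^s$ near $M$, by partial hypoellipticity at a noncharacteristic boundary [Hö, Theorem B.2.9]. Interior ellipticity handles the rest of $\Omega$.

Thus the canonical operators preserve $W^s(\Omega)$, and they are bounded there by the closed graph theorem. Since $s_0$ can approach $\sigma_q(M)$, Theorem C follows. ∎

## 7. Proof of Theorem D

Now $D=\bar\partial_b$, and smooth forms are dense in $\mathcal D$ by Friedrichs' lemma. Applying (5.4) with $\mathcal P=D+D^*$ gives:

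**(F4)** An operator of order zero whose principal symbol vanishes on $\Sigma$ is compact from $\mathcal D$ to $L^2$.

By (5.3), the conjugation hypotheses of Lemma 5.1 therefore hold with $A=\Lambda$ and $B=B_\alpha$, for any D'Angelo form $\alpha$. We must establish the Fredholm property.

### Step 1. An estimate uniform in the twist

Fix a reference pair $(\theta_0,T_0)$ with $\theta_0(T_0)=1$, and let $\ell$ be its Levi form. Define $\mathcal L_a$ on all of $T^{1,0}M$ by requiring $a^c(T_0)=0$. **All constants in this step are independent of $a$.**

In a local orthonormal frame, put $X_j=\bar L_j+a(\bar L_j)$ and $D'=\sum e_jX_j$. Then $D_a-D'$ is a bundle map independent of $a$. The anticommutation relations give
$$D'^*D'+D'D'^*=\sum X_j^*X_j+\sum e_le_j^*[X_l,X_j^*]=\sum X_jX_j^*-\sum e_j^*e_l[X_l,X_j^*].$$
The $X_j$ are covariant derivatives for the connection $d-ia^c$, whose curvature is $-i\,da^c$. So
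$$[X_l,X_j^*]=\ell(L_j,\bar L_l)(-iT_0)+2\mathcal L_a(L_j,\bar L_l)+R_{jl},$$
where $R_{jl}$ is a linear combination of $1$, the $X_i$ and the $X_i^*$, with smooth coefficients independent of $a$.

After integration by parts, the contribution of $R_{jl}$ is absorbed by either $\sum\|X_iw\|^2$ or $\sum\|X_i^*w\|^2$, at the cost of $C\|w\|^2$. Sum over a partition $\sum\chi_\nu^2=1$, and let $T_0$ act through a fixed connection. For both signs we obtain
$$2Q_a(w)\ge\operatorname{Re}\big(\ell^\pm(\mp iT_0)w,w\big)\pm2(\mathcal L_a^\pm w,w)-C\|w\|^2. \tag{7.1}$$

We now use Kohn's microlocalization, as in [KR]. Choose self-adjoint, degree-preserving operators $\Psi_\pm$ of order zero with scalar principal symbols in $[0,1]$. Take them microlocally equal to the identity near $\Sigma^\pm$, with microsupport in $\{\pm\xi(T_0)>0\}$. They preserve $\mathcal D$.

Near the microsupport of $\Psi_\pm$, the operator $\mp iT_0$ agrees microlocally with a first-order operator $\Gamma_\pm$ having positive scalar principal symbol. For small $c>0$, the symbol $\ell^\pm\operatorname{symb}(\Gamma_\pm)-c|\xi|(\ell^\pm)^2$ is nonnegative, where $|\xi|$ refers to a fixed metric. The sharp Gårding inequality for systems says that a first-order operator with nonnegative Hermitian principal symbol has real part bounded below on $L^2$. Applying it in (7.1) gives, for $w=\Psi_\pm v$ and $v\in\mathcal D$,
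$$Q_a(w)\ge c_1\|\ell^\pm w\|_{1/2}^2\pm(\mathcal L_a^\pm w,w)-C_1\|w\|^2-C_1\|v\|_{-1}^2, \tag{7.2}$$
with $c_1>0$.

### Step 2. Splitting the limit complex

Taking $a=0$ in (7.2) shows that $\ell^\pm\Psi_\pm:\mathcal D\to L^2$ is compact. Modulo compact forms on $\mathcal D$,
$$(\beta\wedge u,v)\equiv(u,(\beta\wedge)^*\Psi_+v)+(\beta\wedge\Psi_-u,v).$$
By (F1)–(F3), $B_a$ is therefore admissible for every null-closed $a$.

Fact (F4) applies to $\Psi_\pm^2-\Psi_\pm$, to $1-\Psi_+-\Psi_-$, and to $[D,\Psi_\pm]$ and $[D^*,\Psi_\pm]$. The commutators of $\Psi_\pm$ with bundle maps are compact. By Proposition 4.1(a) and (e), the $\boldsymbol\Psi_\pm$ are complementary orthogonal projections. Their ranges $\mathbf H^\pm$ reduce every $\mathbf D_a$ and every multiplication by a smooth function.

For weakly null $v_\nu$ in $\mathcal D$, we have $Q_a(\Psi_\pm v_\nu)\le Q_a(v_\nu)+o(1)$, because the commutators are compact on $\mathcal D$ and $\Psi_\pm$ has essential norm at most one. Combine this with (7.2) and (F3), and apply Proposition 4.1(d) to $\Psi_\pm\Theta\Psi_\pm$. For null-closed $a$ and any Hermitian bundle map $\Theta$ in a given degree, this gives
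$$\pm\mathcal L_a^\pm-C_1\ge\Theta\ \text{ on }\mathcal N^\pm
\quad\Longrightarrow\quad
\mathbf Q_a(v)\ge(\widehat\Theta v,v) \tag{7.3}$$
for $v\in\mathbf H^\pm$ in the form domain of that degree.

### Step 3. Choosing the three complexes

By (F1), we may multiply $\lambda$ by a constant so that $\mathcal L_{d\lambda}^\pm\ge C_1+1$ on $\mathcal N^\pm$, in degrees $\ge q$ and $\le m-q$ respectively. Fix
$$\kappa=\tfrac14e^{-2(\max\lambda-\min\lambda)},\qquad \tau=\kappa^2/2 .$$
Let $s_0>0$ be arbitrary. Since $\sigma_q=\infty$, there are $\psi_1,\alpha$ satisfying (1.2) with $s=s_0/\tau$. Put $\psi=\tau\psi_1$. For $0\le s\le s_0$, the form
$$\kappa^2\mathcal L_\psi-|\psi-s\alpha|^2-|\psi+s\alpha|^2$$
is $q$-positive on $\mathcal N$.

On $\mathbf H^\pm$, take
$$a=s\alpha\pm d\lambda,\qquad b=-s\alpha\pm d\lambda,\qquad c=\pm(\psi+d\lambda).$$
By (7.3), inequality (3.1) holds on $\mathbf H^+$ in degrees $\ge q$, with $\varepsilon=\kappa^2$. On $\mathbf H^-$ it holds in degrees $\le m-q$ for the adjoint complexes, regarded as complexes with reversed grading.

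Let $\boldsymbol\Phi$ be induced by $e^\lambda$. Proposition 4.1(e), applied to $e^{\pm\lambda}$, gives, for any real form $\gamma$,
$$\boldsymbol\Phi\mathbf D_{\gamma+d\lambda}\boldsymbol\Phi^{-1}=\mathbf D_\gamma,\qquad
\boldsymbol\Phi\mathbf D_{\gamma-d\lambda}^*\boldsymbol\Phi^{-1}=\mathbf D_\gamma^* .$$
By the choice of $\kappa$, Lemma 3.1(ii) applies to $(\mathbf D_a,\mathbf D_b,\mathbf D_c)$ on $\mathbf H^+$ and to $(\mathbf D_b^*,\mathbf D_a^*,\mathbf D_c^*)$ on $\mathbf H^-$. So $\mathbf Q_{s\alpha,-s\alpha}$ is invertible on both summands in degrees $q\le k\le m-q$. By Proposition 4.1(c), $Q_{s\alpha,-s\alpha}$ is Fredholm in these degrees for $0\le s\le s_0$.

### Step 4. Conclusion

Since $\operatorname{Dom}\Lambda^s=W^s(M)$ and $s_0$ is arbitrary, Lemma 5.1 proves the assertions about harmonic forms and canonical operators.

For the two remaining projections, let $f\in W^s$ and $z=(D+D^*)G_kf\in W^s$. Then $(D+D^*)z$ is $f$ minus its harmonic part, so it lies in $W^s$. Thus $\Lambda^sz$ and $(D+D^*)\Lambda^sz$ lie in $L^2$. On smooth forms $\|(D+D^*)v\|^2=Q(v,v)$, so Friedrichs' lemma gives $\Lambda^sz\in\mathcal D$. Hence $Dz=DD^*G_kf$ and $D^*z=D^*DG_kf$ lie in $W^s$.

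Finally, if $q=1$, the remaining operators are
$$G_0=(D^*G_1)(G_1D),\qquad G_m=(DG_{m-1})(G_{m-1}D^*),$$
and the Szegő projection $I-D^*G_1D$. All are exactly regular. ∎

## References

- [AY] M. Adachi, J. Yum, *Diederich–Fornæss and Steinness indices for abstract CR manifolds*, J. Geom. Anal. 31 (2021).
- [Ba] D. Barrett, *Behavior of the Bergman projection on the Diederich–Fornæss worm*, Acta Math. 168 (1992).
- [BC] B. Berndtsson, P. Charpentier, *A Sobolev mapping property of the Bergman kernel*, Math. Z. 235 (2000).
- [BeC] S. Bell, D. Catlin, *Boundary regularity of proper holomorphic mappings*, Duke Math. J. 49 (1982).
- [BS1] H. Boas, E. Straube, *Sobolev estimates for the ∂̄-Neumann operator on domains in ℂⁿ admitting a defining function that is plurisubharmonic on the boundary*, Math. Z. 206 (1991).
- [BS2] H. Boas, E. Straube, *De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the ∂̄-Neumann problem*, J. Geom. Anal. 3 (1993).
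- [Ca] J. Calkin, *Two-sided ideals and congruences in the ring of bounded operators in Hilbert space*, Ann. of Math. 42 (1941).
- [Ch] M. Christ, *Global C^∞ irregularity of the ∂̄-Neumann problem for worm domains*, J. Amer. Math. Soc. 9 (1996).
- [GS] T. Gupta, E. Straube, *Diederich–Fornæss index and global regularity of the complex Green operator: domains with comparable Levi eigenvalues*, preprint.
- [Ha] P. Harrington, *Global regularity for the ∂̄-Neumann operator and bounded plurisubharmonic exhaustion functions*, Adv. Math. 228 (2011).
- [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
- [Ko] J. J. Kohn, *Quantitative estimates for global regularity*, in Analysis and Geometry in Several Complex Variables, Birkhäuser, 1999.
- [KR] T. V. Khanh, A. Raich, *The Kohn–Laplace equation on abstract CR manifolds: Global regularity*, arXiv (2016).
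- [Li] B. Liu, *The Diederich–Fornæss index I: for domains of non-trivial index*, Adv. Math. 353 (2019).
- [LS] B. Liu, E. Straube, *Diederich–Fornæss index and global regularity in the ∂̄-Neumann problem: domains with comparable Levi eigenvalues*, arXiv (2022).
- [PZ] S. Pinton, G. Zampieri, *The Diederich–Fornaess index and the global regularity of the ∂̄-Neumann problem*, Math. Z. 276 (2014).
- [Se] R. Seeley, *Complex powers of an elliptic operator*, Proc. Sympos. Pure Math. 10 (1967).
- [St1] E. Straube, *Lectures on the L²-Sobolev Theory of the ∂̄-Neumann Problem*, EMS, 2010.
- [St2] E. Straube, *Regularity in the ∂̄-Neumann problem, D'Angelo forms, and Diederich–Fornæss index*, survey (2025).
- [SZ] E. Straube, Y. Zeytuncu, *Sobolev estimates for the complex Green operator on CR submanifolds of hypersurface type*, Invent. Math. 201 (2015).
- [Yu] J. Yum, *On the Steinness index*, J. Geom. Anal. 29 (2019); *CR-invariance of the Steinness index*, Math. Z. 297 (2021).
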